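\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{indentfirst}
\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{On crossing numbers and triangulations of dominated knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and notations}

For a knot $k\subset S^3$, let $E(k)$ be its exterior, $c(k)$ its
crossing number, and $t(k)$ the least number of tetrahedra in a
triangulation of $E(k)$. We follow \cite{Ja} and \cite{Th} for the
language of $3$--manifolds.

For an integer $d\ge1$, write $k\ge_d k'$ if some proper map
$E(k)\to E(k')$ of degree $\pm d$ carries a meridian to a meridian.
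If $d=1$ and $k'$ is non-trivial, the condition on meridians follows
from Property~P (see \cite{BBRW}), and $\ge_1$ is the usual
$1$--domination.

A dominated knot is expected to be the simpler one. This is true for
the genus and for the Gromov volume. Boileau, Ni and Wang \cite{BNW}
proved it for the bridge number when the two volumes agree and all
companions of $k$ are prime. For the crossing number the question is
raised in \cite[\S1.2]{BBRW}. Suzuki \cite{Su} answered it for
$2$--bridge knots, and Lackenby \cite{La2} answered it up to a
constant factor when $k'$ is a summand of $k$; see \cite{La3},
\cite{Ke} for the related problem about companions. In each of these
cases the map has a known form. For an arbitrary map the difficulty
is that volume does not see twisting, and the estimates behind the
finiteness theorem of \cite{AL} bound twisting only exponentially.

In this paper we prove linear bounds, with no further assumption on
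$k$ or on the map.

\begin{Theorem}\label{tri}
There is a universal constant $C$ such that
$d\cdot t(k')\le C\,c(k)$ whenever $k\ge_d k'$ and $k'$ is
non-trivial.
\end{Theorem}

\begin{Theorem}\label{alt}
There is a universal constant $C$ such that
$d\cdot c(k')\le C\,c(k)$ whenever $k\ge_d k'$ and $k'$ is
alternating.
\end{Theorem}

The periodic quotients $T(2,dq)\ge_d T(2,q)$, with $d,q$ odd, show
that Theorem~\ref{alt} is optimal apart from the constant. It becomes
false, by an exponential margin, if $c(k)$ is replaced by $t(k)$. Our
constants are large, so the exact inequality asked for in \cite{BBRW}
is not obtained. For non-alternating $k'$ we bound $t(k')$ but not
$c(k')$.

A satellite $1$--dominates its pattern knot. Hence, whatever the
wrapping number, we have

\begin{Corollary}
If $k$ is a satellite with non-trivial pattern knot $k'$, then
$t(k')\le C\,c(k)$. If $k'$ is alternating, then also
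$c(k')\le C\,c(k)$.
\end{Corollary}

Both theorems come from one inequality, Theorem~\ref{flux}, proved in
\S2 after a list of known facts. It bounds the flux of a bounded
$2$--cocycle, multiplied by the number of meridians needed to write
its flux lines, in terms of $c(k)$. Freedman and He \cite{FH} related
flux to crossing numbers in a different setting. Theorem~\ref{tri} is
proved in \S3 and Theorem~\ref{alt} in \S4, and \S5 contains the
example announced above. We first set up the notation.

\begin{Notation}
$A\lesssim B$ means that $A\le CB$ for a universal constant $C$. A
{\it piece} is a component of the JSJ decomposition of $E(k')$. It is
hyperbolic, a $(p,q)$--torus knot exterior, a $(p,q)$--cable space,
or a composing space (a planar surface times $S^1$), and no two
composing spaces are adjacent \cite{Ja}. The total volume of the
hyperbolic pieces is $\vol(k')$. A tilde denotes the universal cover.
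\end{Notation}

\begin{Notation}
In a knot group, a {\it meridian} is any conjugate of the standard
meridian or of its inverse. Let $\|g\|$ be the least number of
meridians with product $g$, and let $\|g\|_\infty=\lim\|g^n\|/n$
(compare \cite{BIP}). If $A$ is an abelian subgroup, then
$\|\cdot\|_\infty$ extends to a seminorm on $A\otimes\R$.
\end{Notation}

\begin{Notation}\label{current}
Let $Y$ be a piece, let $G_i$ be finitely many abelian subgroups of
$\pi_1Y$, and put $V=\bigsqcup\pi_1Y/G_i$. A {\it current} on $Y$ is
a $\pi_1Y$--equivariant family $\omega=(\omega_v)_{v\in V}$ of
alternating real $2$--cocycles on the set of boundary planes of
$\tilde Y$, only finitely many of which are non-zero on any given
triple. Its {\it norm} is
$$\|\omega\|=\sup_{x_0,x_1,x_2}\ \sum_{v\in V}|\omega_v(x_0,x_1,x_2)|.$$
Label the points of $\tilde Y$ equivariantly by boundary planes, each
boundary point by its own plane. Evaluating $\omega$ on the labels of
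the vertices of singular triangles gives a class in
$$H^2(Y,\partial Y;\R[V])\cong H_1(Y;\R[V])\cong\bigoplus_i G_i\otimes\R,$$
which does not depend on the labelling. Its components
$\gamma_i\in G_i\otimes\R$ are the {\it classes} of $\omega$.
\end{Notation}

\section{Currents on pieces and knot diagrams}

We quote four facts from the literature. For the first, let
$\hat E(k)$ be $E(k)$ with its boundary coned off. We lift its cells
to $\widetilde{E(k)}$ with every boundary plane coned off, and we
call the cone points there {\it cusps}.

\begin{Lemma}\label{cycle}{\bf\cite{We}, \cite{IK}}
If $k$ is non-trivial, a minimal diagram decomposes $\hat E(k)$ into
$4c(k)$ tetrahedra with compatibly ordered vertices. After choosing
suitable lifts, the fundamental cycle is a sum of $2c(k)$ terms
$$\pm\big[(o,r,a,b)-(o,\beta r,\beta a,\beta b)\big],$$
where $o,r$ are interior points, $a,b$ are cusps, and $\beta$ is a
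meridian.
\end{Lemma}

Here $o$ and $r$ lie over points above and below the diagram, $a$ and
$b$ are the two strands at a crossing, and $\beta^{\pm1}$ is the
Wirtinger generator of the upper strand; see the formula in
\cite[\S3.2]{IK}. Since $t(k)\lesssim c(k)$, Gromov's inequality gives
$$d\,\vol(k')\lesssim c(k)\qquad\text{if }k\ge_d k'.\leqno(1)$$

\begin{Lemma}\label{thick}{\bf\cite{Th}, \cite{KR}}
Fix $\epsilon$ smaller than the Margulis constant. From a hyperbolic
piece $Y$ remove the $\epsilon$--thin cusps and the $\epsilon$--thin
tubes of radius at least $2$. The remaining manifold $Y_0$ has
uniformly bounded geometry. It has a triangulation with
$\lesssim\vol(Y)$ tetrahedra, whose edges on each flat torus
$T\subset\partial Y_0$ have total length $\lesssim\mathrm{area}(T)$.
\end{Lemma}

\begin{Lemma}\label{twist}{\bf\cite{Me}, \cite{La1}}
Each prime summand of an alternating knot is either a $(2,q)$--torus
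knot or a hyperbolic alternating knot. In the second case it has a
prime reduced alternating diagram whose number of twist regions is at
most a universal constant times its volume.
\end{Lemma}

\begin{Lemma}\label{scl}{\bf\cite{Ca}}
For every $\ell>0$ there is $\delta>0$ such that, in any complete
hyperbolic $3$--manifold, a null-homologous closed geodesic of length
at least $\ell$ has stable commutator length at least $\delta$.
\end{Lemma}

We can now prove the basic inequality.

\begin{Theorem}\label{flux}
Suppose that $k\ge_d k'$ and $k'$ is non-trivial. On some of the
pieces of $E(k')$ choose a current of norm at most $N$, and let the
$\gamma_i$ be the classes of all these currents. Then
$$d\,\sum_i\|\gamma_i\|_\infty\le 2N\,c(k),$$
where $\|\cdot\|_\infty$ is taken in the group of $k'$.
\end{Theorem}

\begin{proof}
Put $E=E(k')$, $G=\pi_1E$ and $\mathcal V=\bigsqcup G/G_i$. We build
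a $3$--cocycle and evaluate it in two ways.

Each lift $\tilde Y\subset\tilde E$ of a piece has the labelling of
Notation~\ref{current}. Extend it as follows: a point outside
$\tilde Y$ is labelled by the plane separating it from the interior
of $\tilde Y$, and a cusp is labelled like the points of its boundary
plane. This gives a $G$--equivariant family of cocycles $\omega_v$,
$v\in\mathcal V$, on triples of points and cusps. The lifts of the
pieces are arranged in a tree, so a triple receives three distinct
labels from at most one of them. Thus $\sum_v|\omega_v|\le N$ on
every triple.

By the Hahn--Banach theorem there are homomorphisms
$\chi_i\co G_i\to\R$ with $|\chi_i(s)|\le\|s\|$ and
$\chi_i(\gamma_i)=\|\gamma_i\|_\infty$. For $g\in G$ put
$$h_i(g)=\inf_{s\in G_i}\big(\chi_i(s)+\|s^{-1}g\|\big)\ \ge\ -\|g\|.$$
Then $h_i(sg)=\chi_i(s)+h_i(g)$ for $s\in G_i$. Since $\|\cdot\|$ is
invariant under conjugation, $|h_i(\beta g)-h_i(g)|\le1$ for every
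meridian $\beta$. Regard $h_i$ as a function on $\tilde E$ by means of
any equivariant map of sets $\tilde E\to G$. For $v=gG_i$ put
$$\xi_v(x,y)=h_i(g^{-1}y)-h_i(g^{-1}x).$$
This is a well-defined equivariant family of $1$--cocycles. Under
Shapiro's isomorphism it corresponds to $(\chi_i)$, and
$$|\xi_v(x,\beta x)|\le1\quad\text{for all $v$, all $x$ and all meridians }\beta.\leqno(2)$$

Let $C_*$ be the chain complex spanned by tuples consisting of points
of $\tilde E$ followed by at most two cusps. It is acyclic, because
we may prefix a fixed point to any tuple. The formula
$$\Theta(x_0,x_1,x_2,x_3)=\sum_{v\in\mathcal V}\xi_v(x_0,x_1)\,\omega_v(x_1,x_2,x_3)$$
defines a $G$--invariant cocycle on $C_*$.

First triangulate $E$ compatibly with its pieces, order the vertices,
and cone off the boundary with the cone point last. On a tetrahedron
containing the cone point the last three vertices have equal labels,
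so $\Theta$ vanishes. On a piece, $\Theta$ is the cup product of
$\xi$ with the current of that piece. By Poincar\'e duality, the
value of $\Theta$ on the fundamental cycle of $\hat E(k')$ is
$\pm\sum\chi_i(\gamma_i)=\pm\sum\|\gamma_i\|_\infty$.

Now let $f\co E(k)\to E$ be the given map. In the coned-off cover of
$E(k)$ all cells except the cusps are permuted freely. Hence any two
equivariant augmentation-preserving chain maps to $C_*$ which send
cusps as $\tilde f$ does are equivariantly homotopic. It follows that
the image of the cycle of Lemma~\ref{cycle} has $\Theta$--value
$\pm d\sum\|\gamma_i\|_\infty$. We use the same letters for the
images, so $\beta$ is now a meridian of $G$. By invariance,
\begin{align*}
\Theta(o,r,a,b)-\Theta(o,\beta r,\beta a,\beta b)
&=\Theta(o,r,a,b)-\Theta(\beta^{-1}o,r,a,b)\\
&=\sum_v\xi_v(o,\beta^{-1}o)\,\omega_v(r,a,b).
\end{align*}
By (2) this has absolute value at most $N$, and there are $2c(k)$
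such terms.
\end{proof}

\section{Proof of Theorem~\ref{tri}}

Let $Y$ be a piece other than a composing space. The hyperbolic
structure on $Y$, or on its base orbifold, gives an equivariant map
$\rho$ from $\tilde Y$ to $\mathbb H^3$ or $\mathbb H^2$ with the
parabolic points added. It sends boundary planes to parabolic points.
We obtain currents by integrating over geodesic triangles, as in
\cite{BG}.

\begin{Lemma}\label{form}
Let $N_i\subset\mathrm{int}\,Y$ be finitely many disjoint thickened
tori or solid tori, vertical if $Y$ is Seifert, and let $G_i$ be the
image of $\pi_1N_i$. Let $\eta$ be a closed $2$--form supported in
$\bigcup N_i$, whose lift is the pull-back by $\rho$ of an invariant
form of pointwise norm $\lesssim1$.

(i) There is a current on $Y$ of norm $\lesssim1$ whose classes are
the Poincar\'e duals of the forms $\eta|N_i$.

(ii) Let $g$ be a loop in $\partial Y$, or a closed geodesic if $Y$
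is hyperbolic, and let $\Delta$ be a $2$--chain in $S^3$ bounded by
$g$. Then $|\int_\Delta\eta|\lesssim\|g\|_\infty$.
\end{Lemma}

\begin{proof}
Identify $V$ with the set of components of the preimage of
$\bigcup N_i$, and let $\eta_v$ be the corresponding part of the
invariant form. For three points of $\rho(\tilde Y)$, let $\omega_v$
be the integral of $\eta_v$ over the geodesic triangle they span.
This triangle meets finitely many of the supports and has area at
most $\pi$, so $\sum_v|\omega_v|\lesssim1$. For a path $\alpha$ let
$u_v(\alpha)$ be the integral of $\eta_v$ over a homotopy between
$\rho\circ\alpha$ and the geodesic with the same ends. By Stokes'
theorem $\eta_v-\omega_v=\delta u_v$ on singular triangles. Moreover
$u_v$ vanishes on paths in $\partial\tilde Y$ and on geodesics.
Replacing the interior vertices by their labels changes $\omega$ by a
further relative coboundary. This proves (i).

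For every lift $\tilde Y$, extend $\rho$ over $\widetilde{E(k')}$ so
that it is constant on each component of the complement. Summing over
all lifts and all $v$, we get $\eta-\bar\omega=\delta\bar u$ on
$E(k')$. As in the proof of Theorem~\ref{flux},
$|\bar\omega|\lesssim1$ on each triangle. The loop $g^n$ and
$\|g^n\|$ meridians in $\partial E(k')$ bound a singular planar
surface made of $\lesssim\|g^n\|+1$ triangles, and $\bar u$ vanishes
on its boundary. Capping it off with meridian discs gives
$n|\int_\Delta\eta|\lesssim\|g^n\|+1$. Divide by $n$ and let
$n\to\infty$.
\end{proof}

Let $Y$ be hyperbolic and let $T$ be a component of $\partial Y_0$.
Let $\alpha_T$ be the slope which is null-homologous in the side of
$T$ in $S^3$ containing $Y_0$, and let $\alpha'_T$ be the slope which
is null-homologous in the other side. They form a basis of $H_1(T)$.
If $T$ bounds a tube, $\alpha'_T$ is the meridian of that tube. Their
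Euclidean lengths satisfy $|\alpha_T|,|\alpha'_T|\gtrsim1$.

\begin{Lemma}\label{tori}
For all real $x,y$ we have
$\|x\alpha_T+y\alpha_T'\|_\infty\gtrsim|x|\,|\alpha_T|$. If
$k\ge_d k'$, then
$$d\,\sum_T|\alpha_T|\,|\alpha'_T|\lesssim c(k),$$
where $T$ runs over the components of $\partial Y_0$ for all
hyperbolic pieces $Y$.
\end{Lemma}

\begin{proof}
The collar of width $1$ on the thin side of $T$ is uniformly
bi-Lipschitz to $T\times[0,1]$. Fix a function $\psi$ on $[0,1]$
equal to $0$ near $0$ and to $1$ near $1$. For any parallel $1$--form
$a$ of unit norm on $T$, the form $\eta_a=d\psi\wedge a$ satisfies
the hypothesis of Lemma~\ref{form}.

First choose $a$ with $a(\alpha_T)=|\alpha_T|$. For integers $x,y$,
represent $x\alpha_T+y\alpha'_T$ by a loop $g$ in $\partial Y$ or on
the core of the tube. Beyond the collar $\alpha'_T$ bounds a chain
which misses the collar, while $\alpha_T$ bounds a chain which meets
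it in $\alpha_T\times[0,1]$. So $\int_\Delta\eta_a=\pm x|\alpha_T|$.
Lemma~\ref{form}(ii) gives the first assertion for integers, hence
for real numbers.

Next choose, for every $T$, a form $a$ with
$a(\alpha'_T)=|\alpha'_T|$. The Poincar\'e dual of $\eta_a$ is
$\gamma_T=x\alpha_T+y\alpha'_T$ with $|x|=|\alpha'_T|$. Therefore
$\|\gamma_T\|_\infty\gtrsim|\alpha_T||\alpha'_T|$. The collars are
disjoint, so Lemma~\ref{form}(i) and Theorem~\ref{flux} apply to all
of them at once.
\end{proof}

\begin{Lemma}\label{seifert}
If $k\ge_d k'$, then $d\sum|pq|\lesssim c(k)$, where the sum is over
all pieces which are $(p,q)$--torus knot exteriors or $(p,q)$--cable
spaces.
\end{Lemma}

\begin{proof}
The base orbifold of such a piece has an embedded cusp of area $1$.
Let $\eta$ be the pull-back of a $2$--form of norm at most $1$ and
integral $\frac12$, supported in a disc in that cusp. Its Poincar\'e
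dual is $\frac12h$, where $h$ is the regular fiber. Two regular
fibers have linking number $\pm pq$ in $S^3$, so Lemma~\ref{form}(ii)
gives $\|h\|_\infty\gtrsim|pq|$. Now apply Theorem~\ref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tri}]
By the {\it size} of a decomposition into polyhedra we mean the total
number of sides of its faces. Subdivision turns it into a
triangulation with a comparable number of tetrahedra.

Each JSJ torus, and also $\partial E(k')$, carries two slopes which
are null-homologous on its two sides in $S^3$. They cut the torus
into one square. We extend these squares over the pieces.

Let $Y$ be hyperbolic, and triangulate $Y_0$ by Lemma~\ref{thick}. On
each $T\subset\partial Y_0$ draw Euclidean geodesics of slopes
$\alpha_T$ and $\alpha'_T$. By averaging over their translates, we
can place them so that they meet the edges of the triangulation in
$\lesssim|\alpha_T|+|\alpha'_T|$ points. If $T$ bounds a cusp, add
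$T\times I$, decomposed as a square times $I$. If $T$ bounds a tube,
add a disc along $\alpha'_T$ and a ball. The result has size
$$\lesssim\ \vol(Y)+\sum_T\big(|\alpha_T|+|\alpha'_T|\big)\ \lesssim\ \vol(Y)+\sum_T|\alpha_T||\alpha'_T|.$$

A $(p,q)$--torus knot exterior or cable space is the exterior of a
link with $\lesssim|pq|$ crossings, and the chosen slopes are the
meridians and the preferred longitudes of that link. So it has a
decomposition of size $\lesssim|pq|$ extending the squares.

In a composing space with $m$ boundary tori, the chosen slopes are
the fibers and the boundary curves of a planar section. So it has a
decomposition of size $\lesssim m$. As composing spaces are not
adjacent, the sum of these $m$ is $\lesssim\vol(k')+\sum|pq|$.

Altogether
$t(k')\lesssim\vol(k')+\sum|\alpha_T||\alpha'_T|+\sum|pq|$. The
theorem follows from (1) and Lemmas~\ref{tori} and~\ref{seifert}.
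\end{proof}

\section{Proof of Theorem~\ref{alt}}

We shall construct currents whose classes are large multiples of the
loops encircling the long twist regions. These loops have definite
norm, by the next lemma.

\begin{Lemma}\label{gap}
Every element $g\ne1$ in the group of a hyperbolic knot satisfies
$\|g\|_\infty\gtrsim1$.
\end{Lemma}

\begin{proof}
If $g$ is not null-homologous, then $\|g\|_\infty\ge1$. Suppose that
it is null-homologous. If $g$ is conjugate into the cusp or into a
tube removed in Lemma~\ref{thick}, then $g=x\alpha_T+y\alpha'_T$ with
$x\ne0$, and Lemma~\ref{tori} applies. Otherwise its geodesic has
length $\gtrsim1$. A null-homologous product of $n$ meridians is a
product of $n/2$ commutators, so Lemma~\ref{scl} applies.
\end{proof}

Until the last proof of this section, $Y$ is the exterior of a
hyperbolic alternating knot, with a diagram as in Lemma~\ref{twist}.
Color the regions black and white. Two regions are {\it adjacent} if
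they share an edge. Since the diagram is prime, they then share
exactly one.

Let $S$ be the white checkerboard surface. The manifold $Y$ cut along
$S$ retracts to a graph $\Gamma$. It has two vertices $+$ and $-$,
above and below the diagram, and one edge through each black region,
labelled by that region. The frontier of a neighborhood of $S$
retracts to a graph $\Gamma'$ with two vertices $(w,\pm)$ for each
white region $w$. All bands of $S$ twist in the same sense. So, for a
suitable orientation of the sphere, the edges of $\Gamma'$ are as
follows: if $w'$ comes next after $w$ counterclockwise around a black
region $U$, then an edge labelled $U$ joins $(w,+)$ to $(w',-)$. The
inclusion is homotopic to the label-preserving map
$\Gamma'\to\Gamma$, and this map is an immersion. (This is the
non-positive curvature of the Dehn complex; see \cite{Wi}.)

Hence $S$ is $\pi_1$--injective, and its lifts to $\tilde Y$ are dual
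to a tree $\mathcal T$. A vertex $u$ of $\mathcal T$ carries a copy
$\tilde\Gamma_u$ of the tree $\tilde\Gamma$. Each edge of
$\mathcal T$ at $u$ gives a {\it wall}. This is a subtree
$P\subset\tilde\Gamma_u$ covering a component of $\Gamma'$, so that
each vertex $x$ of $P$ has a white region $w_P(x)$. The edge at $x$
labelled $U$ lies in $P$ exactly when $U$ is adjacent to $w_P(x)$.

A lift $Z$ of the black surface is a tree of ideal polygons, which
are copies of black regions. Their sides lie in lifts of $S$. The
sides of one polygon lie in the walls through the corresponding edge
of $\tilde\Gamma_u$, and these walls are distinct. So the tree of
polygons of $Z$ immerses, and hence embeds, in $\mathcal T$. In
particular a boundary line of $Z$ traces a line in $\mathcal T$,
which consists of all the lifts of $S$ meeting that boundary plane of
$\tilde Y$. The stabilizer of the plane translates this line. We can
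therefore choose, equivariantly, one end of the line for every
boundary plane $x$. Let $P_u(x)$ be the wall at $u$ leading to this
end.

\begin{Notation}
A {\it ring} is a pair $R,R'$ of black regions which meet at a
crossing and are both adjacent to exactly $M\ge100$ white regions.
Number these $w_0,\dots,w_{M-1}$ counterclockwise around $R$. Arcs
from the center of $R$ to the center of $R'$, one through each $w_i$,
cut the sphere into $M$ {\it lunes}. A region other than $R$ and $R'$
has a {\it position} $\sigma\in\R/M\mathbb Z$. It is $i$ for $w_i$,
and $i+\frac12$ for the lune between $w_i$ and $w_{i+1}$ and for the
regions inside it. Adjacent regions have positions at most $\frac12$
apart, and regions meeting at a crossing have positions at most $1$
apart.

A family of rings $(R_j,R'_j)$ is {\it sparse} if each $R'_j$ belongs
to no other ring of the family.
\end{Notation}

Fix a sparse family. The following lemma plays the role of
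Behrstock's inequality \cite{Be}.

\begin{Lemma}\label{lune}
Let $j\ne j'$. Let $\Lambda$ be the lune of ring $j$ containing
$R'_{j'}$, and let $\Lambda'$ be the lune of ring $j'$ containing
$R'_j$. Every region which does not meet $\Lambda$ lies in $\Lambda'$
and is not adjacent to $R'_{j'}$.
\end{Lemma}

\begin{proof}
The regions adjacent to $R'_{j'}$ meet $\Lambda$. So does $R_{j'}$,
which therefore lies in $\Lambda$ or equals $R_j$. Thus all the arcs
of ring $j'$ can be drawn in $\bar\Lambda$. The complement of
$\bar\Lambda$ is connected and meets $R'_j$, so it lies in
$\Lambda'$.
\end{proof}

An {\it axis} is a line $v$ in some $\tilde\Gamma_u$ whose edges are
labelled alternately $R$ and $R'$, for a ring $(R,R')$ of the family.
Its stabilizer is generated by a conjugate of the loop $\lambda=RR'$
of $\Gamma$. Number the vertices of $v$ by integers, so that the
$R$--edges are $[2m,2m+1]$ and run from $+$ to $-$, and put
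$\bar n=2\lfloor n/2\rfloor$. An {\it exit} of $v$ is an edge not in
$v$ at a vertex $n$ of $v$. If its label is $U$, its {\it value} is
$\bar n-\sigma(U)\in\R/M\mathbb Z$.

For a wall $P\subset\tilde\Gamma_u$ define
$\pi_v(P)\in\R/M\mathbb Z$ as follows. If $P$ misses $v$, it is the
value of the exit towards $P$. Otherwise it is
$\bar n-\sigma(w_P(n))$, where $n$ is the first vertex of $P\cap v$,
or any even vertex if $v\subset P$. (By periodicity $P\cap v$ is not
a ray.)

Consider a step from $n$ to $n+1$ in $P\cap v$. The white region
moves counterclockwise around $R$ or clockwise around $R'$. So its
position increases by $1$, $\frac12$ or $0$, according as two, one or
none of the two white regions are among the $w_i$. At an interior
vertex of $P\cap v$ the white region is one of the $w_i$. Hence
$n-\sigma(w_P(n))$ varies by at most $1$ along $P\cap v$, and it is
constant if $v\subset P$. This shows that $\pi_v(P)$ is well defined,
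and that:

\begin{itemize}
\item[(a)] If $n\in P\cap v$, then $\pi_v(P)$ is within $2$ of
$\bar n-\sigma(w_P(n))$. They are equal if neither $w_P(n)$ nor any
white region meeting it at a crossing is adjacent to $R'$, for then
$P\cap v$ is a vertex or a single $R$--edge.
\item[(b)] If $y\in P\setminus v$, then $\pi_v(P)$ is within $3$ of
the value of the exit towards $y$.
\end{itemize}

Let $\phi\co\R/M\mathbb Z\to\R$ be the identity on $[-20,20]$ and
zero elsewhere. Put
$$\kappa_v(P,P')=\phi\big(\pi_v(P')-\pi_v(P)\big),\qquad
\Omega_v(P_0,P_1,P_2)=\sum_{i\bmod3}\kappa_v(P_i,P_{i+1}).$$
These do not depend on the numbering of $v$. We have
$|\Omega_v|\le60$. Moreover $\Omega_v=0$ if two of the $\pi_v(P_i)$
are equal, or if all three are within $20$ of one another.

\begin{Lemma}\label{few}
For any three walls $P_0,P_1,P_2$ in $\tilde\Gamma_u$, at most $210$
axes $v$ satisfy $\Omega_v(P_0,P_1,P_2)\ne0$.
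\end{Lemma}

\begin{proof}
Write $\pi_i=\pi_v(P_i)$. By Helly's theorem for trees, some vertex
$z$ lies in the convex hull of $P_i\cup P_l$ for all $i\ne l$. Let
$z_i$ be the vertex of $P_i$ nearest to $z$. The segments $[z,z_i]$
meet only in $z$. Mark $z$, and for $i\ne l$ mark the point of
$P_l\cap[z,z_i]$ farthest from $z$, if this set is not empty. At most
$7$ vertices are marked.

\medskip
\noindent{\bf Claim 1.\;} If $v$ contains no marked vertex, then
$\Omega_v=0$.

\begin{proof}
The branch at $z$ containing $v$ contains at most one $z_i$; say it
contains neither $z_1$ nor $z_2$. Then the exits of $v$ towards $z$,
$z_1$ and $z_2$ coincide. If $P_1$ and $P_2$ both miss $v$, then
$\pi_1=\pi_2$. So suppose that $P_1$ meets $v$. It then contains the
path from $z$ to $v$. If $[z,z_0]$ misses $v$, the exit towards $z_0$
is the exit towards $z$. Otherwise $P_1\cap[z,z_0]$ reaches $v$, and
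it goes on beyond $v$ because its end is marked. In both cases the
exit towards $z_0$ is an exit towards a point of $P_1$. By (b),
$\pi_0$ and $\pi_2$ are within $6$ of $\pi_1$.
\end{proof}

Now fix a marked vertex $x$. Each ring has one axis $v$ through $x$.
Let $x_i$ be the vertex of $P_i$ nearest to $x$. Discard $v$ if
$v\cap[x,x_i]$ contains an $R'$--edge for some $i$. There is then
such an edge among the first two edges of $[x,x_i]$, and by
sparseness it determines $v$. So we discard at most $6$ axes.

For any other axis, $v\cap[x,x_i]$ ends at a vertex $n_i$ which is
the first or second vertex of $[x,x_i]$, and $\bar n_i=\bar x$. If
$n_i=x_i$, let $U_i=w_{P_i}(x_i)$. If not, then $P_i$ misses $v$, and
we let $U_i$ be the label of the exit towards $P_i$. There are at
most $8$ possibilities for the triple $(U_0,U_1,U_2)$. By (a),
$\pi_i$ is within $2$ of $\bar x-\sigma(U_i)$, with equality if $U_i$
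is black or satisfies the condition in (a).

\medskip
\noindent{\bf Claim 2.\;} For a given triple $(U_0,U_1,U_2)$, at most
$3$ of these axes have $\Omega_v\ne0$.

\begin{proof}
Suppose that the axes of rings $j\ne j'$ both have $\Omega_v\ne0$,
and let $\Lambda,\Lambda'$ be as in Lemma~\ref{lune}. Call $U_i$ {\it
far} if its position in ring $j$ is at distance at least $2$ from
that of $\Lambda$. Then neither $U_i$ nor any white region meeting it
at a crossing meets $\Lambda$. By Lemma~\ref{lune}, $U_i$ lies in
$\Lambda'$, and $\pi_i=\bar x-\sigma(\Lambda')$ holds exactly on the
axis of ring $j'$. So at most one $U_i$ is far.

In ring $j$ two of the three positions are more than $16$ apart.
Hence exactly one region $U_{i(j)}$ is far. The other two are the
only pair whose positions are within $4$ of each other, so $i(j)$
does not depend on $j'$. We have $U_{i(j)}\subset\Lambda'$, whereas
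by symmetry $U_{i(j')}$ does not meet $\Lambda'$. Thus
$j\mapsto i(j)$ is injective.
\end{proof}

The total is at most $7(6+8\cdot3)=210$.
\end{proof}

For an axis $v\subset\tilde\Gamma_u$ and boundary planes
$x_0,x_1,x_2$ of $\tilde Y$, define
$$\omega_v(x_0,x_1,x_2)=\Omega_v\big(P_u(x_0),P_u(x_1),P_u(x_2)\big).$$

\begin{Lemma}\label{class}
$\omega$ is a current on $Y$ of norm $\lesssim1$. Its classes are
$\pm M_j\lambda_j$, one for each ring $j$ of the family.
\end{Lemma}

\begin{proof}
Three ends of $\mathcal T$ lie in three distinct directions from at
most one vertex $u$. So $\|\omega\|\le210\cdot60$ by Lemma~\ref{few}.

Fix an axis $v\subset\tilde\Gamma_u$. Let $Z$ be the lift of the
black surface containing the polygon $R$ dual to the edge $[0,1]$ of
$v$. Since the tree of $Z$ embeds in $\mathcal T$, the surface $Z$
meets $v$ only once. So it projects to a properly embedded surface in
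$\tilde Y/\langle\lambda\rangle$ which crosses $\lambda$ once.
Therefore the class in question is $\pm\omega_v(Z)\lambda$, where
$\omega_v(Z)$ is the finite sum of the values of $\omega_v$ on the
ideal polygons of $Z$.

Let $P_1,\dots,P_L$ be the walls containing the sides of $R$, in
cyclic order. The map $P_u$ sends the ideal vertex between sides $l$
and $l+1$ to a wall $Q_l\in\{P_l,P_{l+1}\}$. Every other ideal vertex
of $Z$ lies beyond some side $l$ and is sent to $P_l$. Beyond side
$l$, only the first polygon which is not a bigon can have vertices
sent to three different walls. Hence
$$\omega_v(Z)=\sum_l\kappa_v(Q_{l-1},Q_l)+\sum_l\Omega_v(Q_{l-1},P_l,Q_l)
=\sum_l\kappa_v(P_l,P_{l+1}).$$
The regions $w_{P_l}(0)$ are the white neighbors of $R$ in cyclic
order. Their positions go once around $\R/M\mathbb Z$ in steps of at
most $1$. By (a), $\pi_v(P_l)$ is within $2$ of $-\sigma(w_{P_l}(0))$.
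So each step lies in the range where $\phi$ is the identity, and the
last sum is $\pm M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alt}]
We may assume that $k'$ is non-trivial. The number $c(k')$ is at most
the sum of the crossing numbers of the prime summands, whose
exteriors are pieces of $E(k')$. By Lemma~\ref{seifert}, the torus
summands contribute $\lesssim c(k)/d$. Give the hyperbolic summands
the diagrams of Lemma~\ref{twist}. By (1), their twist regions with
at most $100$ crossings contribute $\lesssim c(k)/d$.

A twist region with $m>100$ crossings has $m-1$ bigons of one color.
By symmetry it suffices to count those with white bigons. The two
black regions along such a twist region form a ring, and the bigons
are among the $w_i$. So it remains to prove that
$d\sum M_j\lesssim c(k)$, where the sum is over all rings of all the
diagrams.

The rings of one diagram are the edges of a simple planar graph on
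its black regions. Such a graph is a union of three forests, and a
forest is a union of two forests of stars. Taking $R'$ to be a leaf,
we divide the rings into six sparse families. Choose one of the six
in each diagram, and apply Theorem~\ref{flux} to the currents of
Lemma~\ref{class}. We get
$$d\,\sum_j M_j\|\lambda_j\|_\infty\lesssim c(k),$$
where $j$ runs over the chosen rings. The group of $k'$ retracts onto
the group of each summand, sending meridians to meridians. So
$\|\lambda_j\|_\infty\gtrsim1$ by Lemma~\ref{gap}. Adding six such
inequalities completes the proof.
\end{proof}

\section{An example}

The proof of Theorem~\ref{flux} uses more than the number of
tetrahedra in Lemma~\ref{cycle}: it uses that they are paired by
meridians. This cannot be avoided.

\begin{Example}
We construct knots $k_n\ge_1k'_n$ such that $k'_n$ is alternating,
$t(k_n)\lesssim n$, and $c(k'_n)$ grows exponentially.

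Let $p=F_n$ and $q=F_{n+1}$ be consecutive Fibonacci numbers,
$n\ge3$. Since $F_{n-1}F_{n+1}-F_n^2=\pm1$, the exterior of $T(p,q)$
is obtained, up to orientation, from the product of a pair of pants
and a circle by fillings of slopes $F_{n-1}/F_n$ and $-F_n/F_{n+1}$.
The meridian is the remaining boundary curve of the pair of pants.
Layered solid tori give a triangulation with $\lesssim n$ tetrahedra
in which the meridian and the fiber are edges.

Let $k_n$ be the Whitehead double of $T(p,q)$ with the framing given
by the fiber. Its exterior is obtained by attaching a fixed
triangulation of the Whitehead link exterior, so $t(k_n)\lesssim n$.
The fiber has slope $pq$. Hence the de-satellization of $k_n$ is a
twist knot $k'_n$ with $pq$ full twists, and
$c(k'_n)\ge2F_nF_{n+1}$.
\end{Example}

\end{document}
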